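\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}

\begin{document}

\title[Gaps and the vanishing mass conjecture]{Spectral gaps and the vanishing mass conjecture for operators of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences of vector measures which satisfy a linear PDE and concentrate on small sets. We prove the vanishing mass conjecture of Bouchitt\'e for operators of arbitrary order, with continuous coefficients and without rank conditions. It was previously known for first order operators. The conjecture is the top-dimensional case of a theorem on concentration below any given integer dimension. The proof combines the projection of a measure onto a gap in its spectrum with the choice of an extremal concentration.
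\end{abstract}

\maketitle

\section{Introduction}

This paper carries the gap principle of Ayoush and Wojciechowski \cite{AW} over from a single measure to concentrating sequences, and uses it to prove the vanishing mass conjecture for operators of any order. The principle says that a measure whose wave front set avoids an $\ell$-dimensional subspace has dimension at least $\ell$. It builds on \cite{Br} and \cite{RW}, and its proof has two steps. One localizes the measure, and then projects it onto the gap, where the Fourier transform is under control. For a sequence of vector measures the values may oscillate at all scales, so we shall look for gaps attached to \emph{averages} of the values. This leads to the following notions.

Let $\Omega\subset\R^n$ be open, let $k\geq1$, and let $A_\alpha$, $|\alpha|=k$, be continuous functions on $\Omega$ with values in real $m'\times m$ matrices. We put
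\[
\A w=\sum_{|\alpha|=k}\partial^\alpha(A_\alpha w),\qquad A(x,\xi)=\sum_{|\alpha|=k}A_\alpha(x)\xi^\alpha .
\]

\begin{definition}
Let $1\leq\ell\leq n$. A vector $v\in\R^m$ has an \emph{$\ell$-dimensional gap} at $x$ if there is an $\ell$-dimensional subspace $P\subset\R^n$ such that $A(x,\xi)v\neq0$ for all $\xi\in P\setminus\{0\}$. The set of vectors without such a gap is denoted by $\Lambda^\ell_x$.
\end{definition}

This is a closed cone containing $0$, the $\ell$-wave cone of \cite{ADHR}. In particular $\Lambda_x^n=\bigcup_{\xi\neq0}\ker A(x,\xi)$ is the usual wave cone. We drop $x$ when the coefficients are constant.

\begin{definition}
Write $\HH^\ell_\infty(E)=\inf\{\sum s_i^\ell\colon E\subset\bigcup B(x_i,s_i)\}$. A sequence of positive measures $\mu_j$ on $\Omega$ is \emph{$\ell$-thin} if there are Borel sets $E_j$ with $\HH^\ell_\infty(E_j)\to0$ and $\mu_j(\Omega\setminus E_j)\to0$.
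\end{definition}

\begin{definition}
Write $[\sigma]=\int v\,d\sigma(v)$ for the barycenter of a probability measure $\sigma$ on $\R^m$. Given a closed set $\Gamma\subset\R^m$, we call a probability measure $\nu$ \emph{$\Gamma$-balanced} if $\nu=\int\sigma\,d\pi(\sigma)$, where $\pi$ is a probability measure on the set of those $\sigma$ for which $[\sigma]\in\Gamma$.
\end{definition}

We consider $\R^m$-valued measures $u_j$ which satisfy, in $\mathcal D'(\Omega)$,
\begin{equation}\label{pde}
\A u_j=\sum_{|\alpha|\leq k}\partial^\alpha g_{j,\alpha},\qquad
\sup_j\sum_{|\alpha|<k}\|g_{j,\alpha}\|<\infty,\qquad
\sum_{|\alpha|=k}\|g_{j,\alpha}\|\to0 .
\end{equation}
Here $g_{j,\alpha}$ are measures and $\|\cdot\|$ is the total variation. Lower order terms and measure data are thus allowed.

\begin{thm}\label{main}
Let $\mu_j$ be an $\ell$-thin sequence with $\sup_j\mu_j(\Omega)<\infty$, and let $\tau_j$ be Borel maps from $\Omega$ to a compact convex set $K\subset\R^m$. Suppose that $u_j=\tau_j\mu_j$ satisfy \eqref{pde}, and that a measure $\mu$ and probability measures $\nu_x$ describe the limit
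\begin{equation}\label{young}
\int h(x,\tau_j(x))\,d\mu_j(x)\longrightarrow\int\!\!\int h(x,v)\,d\nu_x(v)\,d\mu(x),\qquad h\in C_c(\Omega\times\R^m).
\end{equation}
Then $\nu_x$ is $\Lambda^\ell_x$-balanced for $\mu$-almost every $x$.
\end{thm}

A limit \eqref{young} always exists along a subsequence. Hence, for constant coefficients, Jensen's inequality gives
\begin{equation}\label{ineq}
\liminf_{j\to\infty}\int\phi\, f(\tau_j)\,d\mu_j\geq0
\end{equation}
for every $0\leq\phi\in C_c(\Omega)$ and every convex $f\colon\R^m\to\R$ which is non-negative on $\Lambda^\ell$.

The case $\ell=n$ is the vanishing mass conjecture. It was posed by Bouchitt\'e \cite{Bou} for the divergence, in connection with the optimal design of light elastic structures (see also \cite{BIR}), and was later extended to general linear constraints. It is stated in two forms. The first one concerns the \emph{distribution of directions} of a function $u\in L^1(\Omega;\R^m)$, that is, the image of the measure $|u|\,dx$ under $u/|u|$.

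\begin{cor}\label{L1}
Let $\Omega$ be bounded and let $\A$ have constant coefficients. Suppose that functions $u_j$ with $\|u_j\|_{L^1}=1$ satisfy \eqref{pde}, tend to $0$ in measure, and converge weakly$^*$ on $\overline\Omega$ to a measure $u$ with $u(\partial\Omega)=0$. Then every weak limit point of their distributions of directions is $\Lambda^n$-balanced.
\end{cor}

The second form is the original one, in which a structure of vanishing volume carries a stress of bounded energy.

\begin{cor}\label{L2}
Let $\omega_j\subset\Omega$ satisfy $0<|\omega_j|\to0$, and let $\mu_j=|\omega_j|^{-1}\one_{\omega_j}dx$. Suppose that $\sup_j\int|\tau_j|^2d\mu_j<\infty$, that $u_j=\tau_j\mu_j$ satisfy \eqref{pde}, and that \eqref{young} holds. Then $\nu_x$ is $\Lambda^n_x$-balanced for $\mu$-almost every $x$. If the coefficients are constant and $F,G\colon\R^m\to[0,\infty)$ are convex functions with $G\leq F$ on $\Lambda^n$, then
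\[
\liminf_{j\to\infty}\int F(\tau_j)\,d\mu_j\geq\int G([\nu_x])\,d\mu(x).
\]
\end{cor}

When the wave cone spans the target space, Corollary~\ref{L1} is a characterization.

\begin{thm}\label{converse}
Let $\A$ have constant coefficients, let $\Lambda^n$ span $\R^m$, and let $\Omega=(0,1)^n$. Every $\Lambda^n$-balanced measure on the unit sphere is the limit of the distributions of directions of some bounded functions $u_j$ such that
\begin{equation}\label{gen}
\|u_j\|_{L^1}=1,\qquad|\{u_j\neq0\}|\to0,\qquad|u_j|\,dx\overset{*}{\rightharpoonup}dx\ \text{ on }\overline\Omega,
\end{equation}
and such that \eqref{pde} holds with $\|g_{j,\alpha}\|\to0$ for all $|\alpha|\leq k$.
\end{thm}

The closest earlier work is due to Gennaioli and Rindler \cite{GR}. Using the heat flow, they proved Corollary~\ref{L1} for $\A$-free sequences when $k=1$. They also proved the converse, with exactly $\A$-free sequences, for first order operators of constant rank with spanning wave cone. Estimates on thin sets for first order systems were then obtained in \cite{FT} and \cite{DGPR}, with applications to the anisotropic Michael--Simon inequality, and the case $k=1$, $\ell<n$ of Theorem~\ref{main} is closely related to them. Earlier results on sequences \cite{ADHRS,AA} require the values to stay in a cone of small aperture. For a single measure and any $k$, the restriction of the values to $\Lambda^\ell$ on small sets was proved in \cite{DR} for $\ell=n$ and in \cite{ADHR} for all $\ell$. To our knowledge the conjecture was open for $k\geq2$. This range includes symmetric gradients and bending moments of plates (Examples~\ref{BD} and~\ref{plate}).

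Our argument does not use the heat flow. If \eqref{ineq} fails, we minimize the mean of $f$ minus the squared length of the barycenter over all concentrations. The barycenter of an almost minimizer has a gap. We cut the minimizer into small pieces which are again concentrations, and minimality forces the pieces to have almost the same barycenter. The projection onto the gap shows that this is impossible.

\section{Gaps and projections}

In this section the coefficients are constant, $\ell$ is fixed, and $K$ is a compact convex subset of the closed unit ball of $\R^m$. We prove one lemma about projections and one about localization. Both concern the following normalized objects.

\begin{definition}
Let $\rho\geq0$ be a bounded function on $\R^n$, supported in the closed unit ball, with $\int\rho=1$. Let $\tau\colon\R^n\to K$ be a Borel map, and let $L\geq0$, $\delta>0$. We call $(\rho,\tau)$ an \emph{$(L,\delta)$-pair} if there are bounded functions $g_\alpha$, supported in the closed unit ball, and a Borel set $E$ such that
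\[
\A(\tau\rho)=\sum_{|\alpha|\leq k}\partial^\alpha g_\alpha\ \text{ in }\R^n,\qquad\sum_{|\alpha|<k}\|g_\alpha\|_1\leq L,
\]
\[
\sum_{|\alpha|=k}\|g_\alpha\|_1+\int_{\R^n\setminus E}\rho+\HH^\ell_\infty(E)\leq\delta .
\]
The \emph{barycenter} of the pair is the vector $\int\tau\rho\in K$.
\end{definition}

For an $\ell$-dimensional subspace $P$ we denote by $\Pi$ the orthogonal projection onto $P$. If $Q\subset P$ is a cube, then $d_Q$ is its side, $|Q|=d_Q^\ell$, and $NQ$ is the concentric cube with side $Nd_Q$.

The first lemma says that if the projection onto a gap of $b$ is concentrated on small cubes, then the averages of $\tau$ over these cubes cannot all be close to $b$. It follows the slicing argument of \cite{RW,AW}. The use of a weak type estimate together with positivity comes from \cite{All,DR,ADHR}.

\begin{lem}\label{gap}
For any $c_0>0$ and $L\geq0$ there is $\kappa\in(0,1)$ with the following property. Let $(\rho,\tau)$ be an $(L,\kappa)$-pair, let $b\in K$, and let $P$ be an $\ell$-dimensional subspace on which $|A(\xi)b|\geq c_0|\xi|^k$. Suppose that countably many cubes $Q\subset P$ and Borel functions $\varphi_Q\geq0$, supported in $2Q$, satisfy
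\[
\sum_Q|Q|\leq\kappa,\qquad\sum_Q\varphi_Q\leq1,\qquad\sum_Q\int\varphi_Q(\Pi x)\rho(x)\,dx\geq1-\kappa .
\]
Then
\begin{equation}\label{deviation}
\sum_Q\Big|\int\varphi_Q(\Pi x)\,(\tau(x)-b)\,\rho(x)\,dx\Big|\geq\kappa .
\end{equation}
\end{lem}

\begin{proof}
Below $C$ depends only on $\A$ and $c_0$. Let $\lambda$, $S$ and $h_\alpha$ be the pushforwards of $\rho$, $(\tau-b)\rho$ and $g_\alpha$ under $\Pi$. They are bounded functions supported in the unit ball of $P$, with $\int\lambda=1$, $|S|\leq2\lambda$ and $\|h_\alpha\|_1\leq\|g_\alpha\|_1$. The Fourier transform of a pushforward is the restriction of the Fourier transform to $P$. With the convention $\hat w(\xi)=\int e^{-ix\cdot\xi}w\,dx$ we get
\[
i^kA(\xi)\big(b\hat\lambda(\xi)+\hat S(\xi)\big)=\sum_{|\alpha|\leq k}(i\xi)^\alpha\hat h_\alpha(\xi),\qquad\xi\in P .
\]
The row vector $a(\xi)=(A(\xi)b)^t/|A(\xi)b|^2$ is smooth on $P\setminus\{0\}$ and homogeneous of degree $-k$. Its derivatives on the unit sphere are bounded in terms of $\A$ and $c_0$. Multiplying by it, we obtain
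\begin{equation}\label{solve}
\hat\lambda=-aA\hat S+\sum_{|\alpha|\leq k}i^{|\alpha|-k}\xi^\alpha a\,\hat h_\alpha .
\end{equation}

Fix a radial Schwartz function $\psi$ on $P$ whose Fourier transform has compact support and equals $1$ near the origin. For $0<t\leq1$ put $\psi_t=t^{-\ell}\psi(\cdot/t)$, and multiply \eqref{solve} by $1-\hat\psi(t\xi)$. If $|\alpha|<k$, then
\[
(1-\hat\psi(t\xi))\xi^\alpha a(\xi)=t^{k-|\alpha|}s_\alpha(t\xi),\qquad s_\alpha=(1-\hat\psi)\xi^\alpha a .
\]
The function $s_\alpha$ is a smooth symbol of order at most $-1$. By a dyadic decomposition it is the Fourier transform of a function with $L^1$ norm at most $C$. Therefore
\begin{equation}\label{highpass}
\lambda-\psi_t*\lambda=TS+\sum_{|\alpha|=k}T_\alpha h_\alpha+h,\qquad\|h\|_1\leq CtL .
\end{equation}
The multipliers of $T$ and $T_\alpha$ have derivatives of each order $\beta$ bounded by $C_\beta|\xi|^{-|\beta|}$, uniformly in $t$. Hence these operators are of weak type $(1,1)$, and away from the origin the gradients of their kernels are bounded by $C|y|^{-\ell-1}$ (\cite{St2}, Chapters I and VI).

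Suppose that \eqref{deviation} fails, so that the vectors $a_Q=\int\varphi_QS$ satisfy $\sum|a_Q|<\kappa$. Put
\[
S_Q=\varphi_QS-a_Q|Q|^{-1}\one_Q,\qquad
S'=S-\sum_QS_Q=\Big(1-\sum_Q\varphi_Q\Big)S+\sum_Qa_Q|Q|^{-1}\one_Q .
\]
Then $\|S'\|_1\leq3\kappa$ and $\sum\|S_Q\|_1\leq4$. Each $S_Q$ has mean zero and is supported in $2Q$. Thus, for $N\geq4\sqrt\ell$, the kernel estimate gives
\[
\sum_Q\int_{P\setminus NQ}|TS_Q|\leq\frac CN\sum_Q\|S_Q\|_1\leq\frac CN .
\]
Let $B$ be the ball of radius $2$ in $P$ centered at the origin, and let
\[
X=\bigcup_QNQ\ \cup\ \Big\{|TS'|+\sum_{|\alpha|=k}|T_\alpha h_\alpha|>\frac1{8|B|}\Big\}.
\]
By the weak type estimate, $|X|\leq(N^\ell+C)\kappa$. All the functions $\varphi_Q$ vanish outside $X$, so $\int_{P\setminus X}\lambda\leq\kappa$. We estimate $\psi_t*\lambda$ by $Ct^{-\ell}$ on $X$, and by \eqref{highpass} on $B\setminus X$. This yields
\[
\int_B|\psi_t*\lambda|\leq Ct^{-\ell}(N^\ell+C)\kappa+\kappa+\frac18+\frac CN+CtL .
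\]
Since $\lambda$ is a probability density on the unit ball, the left side is at least $1-\int_{|y|>1/t}|\psi|$. Choose $t$ small, then $N$ large, and then $\kappa$ small. The left side exceeds $3/4$ and the right side is less than $1/2$, a contradiction.
\end{proof}

The second lemma produces cubes to which the first one applies. They are small, but large enough for the pieces of the pair to stay thin after rescaling. By a \emph{rescaling} of a pair we mean the change of variables $x=x_0+ry$, with $\rho$ treated as a measure and $\tau$ as a function. It does not change $\int f(\tau)\rho$ for any $f$.

\begin{lem}\label{split}
There is $C_0\geq1$, depending only on $\A$, with the following property. Let $(\rho,\tau)$ be an $(L,\delta)$-pair, let $P$ be an $\ell$-dimensional subspace, and suppose that
\[
M\geq C_0(1+L)^\ell,\qquad M\delta\leq2^{-\ell}.
\]
Then there are countably many cubes $Q\subset P$, functions $\varphi_Q\geq0$ supported in $2Q$, and decompositions $\varphi_Q\circ\Pi=\sum_{R\in\mathcal R_Q}\varphi_R$ with $\varphi_R\geq0$, such that the weights $p_R=\int\varphi_R\rho$ satisfy:
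\begin{enumerate}
\item $\sum_Q|Q|\leq C_0/M$, $\ \sum_Q\varphi_Q\leq1$, and $\sum_Rp_R\geq1-\delta$;
\item if $p_R>0$, then a rescaling of $(p_R^{-1}\varphi_R\rho,\tau)$ is an $(L_R,\delta_R)$-pair, where
\[
\sum_Rp_RL_R\leq C_0,\qquad\sum_Rp_R\delta_R\leq C_0M\delta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Here $C$ and $C_1$ depend only on $\A$. Cover $E$ by open balls $B(x_i,s_i)$ with $\sum s_i^\ell\leq2\delta$. Let $\zeta$ be the measure on $P$ which gives mass $s_i^\ell/\delta$ to the point $\Pi x_i$ for every $i$, and put
\[
U=\{y\in P\colon\zeta(B(y,s))>Ms^\ell\text{ for some }s>0\}.
\]
This set is open, and $|U|\leq C/M$ by the maximal inequality. It contains $\Pi(E)$, because $M\delta<1$.

Take the Whitney cubes $Q$ of $U$ and the associated smooth partition of unity (\cite{St1}, Chapter VI). Thus $\sum\varphi_Q=\one_U$, the supports of $\varphi_Q$ lie in $2Q$ and have bounded overlap, and $|\partial^\beta\varphi_Q|\leq C_\beta d_Q^{-|\beta|}$. Moreover, there are points $y_Q\in P\setminus U$ with $2Q\subset B(y_Q,C_1d_Q)$. Identify $P^\perp$ with $\R^{n-\ell}$, and fix a smooth $\chi\geq0$, supported in $[-1,1]^{n-\ell}$, whose integer translates sum to $1$. For $R=(Q,z)$ with $z\in\Z^{n-\ell}$ put
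\[
\varphi_R(x)=\varphi_Q(\Pi x)\,\chi\big(d_Q^{-1}(x-\Pi x)-z\big).
\]
If $\ell=n$ the second factor is absent. Property (1) is now clear. The supports of the functions $\varphi_R$ have bounded overlap, and each lies in a ball $B(x_R,r_R)$ with $r_R=2\sqrt n\,d_Q$. As $d_Q^\ell\leq C/M$, we have $r_R(1+L)\leq1$ once $C_0$ is large enough. We rescale $B(x_R,r_R)$ to the unit ball.

Let us check that the pieces are thin. Suppose that the projection of $B(x_i,s_i)$ meets $2Q$. Then $|\Pi x_i-y_Q|<s_i+C_1d_Q$. Since $y_Q\notin U$, it follows that
\[
s_i^\ell\leq M\delta\,(s_i+C_1d_Q)^\ell\leq2^{-\ell}(s_i+C_1d_Q)^\ell ,
\]
so $s_i\leq C_1d_Q$. Hence all such points $\Pi x_i$ lie in $B(y_Q,2C_1d_Q)$. Using $y_Q\notin U$ once more, we see that the corresponding numbers $s_i^\ell$ sum to at most $M\delta(2C_1d_Q)^\ell$. Consequently
\begin{equation}\label{content}
\HH^\ell_\infty(E\cap\supp\varphi_R)\leq CM\delta\,r_R^\ell .
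\end{equation}

Next we localize the equation by means of the identity
\begin{equation}\label{leibniz}
\varphi\,\partial^\alpha w=\sum_{\beta\leq\alpha}(-1)^{|\alpha-\beta|}\binom\alpha\beta\partial^\beta\big(w\,\partial^{\alpha-\beta}\varphi\big).
\end{equation}
It gives $\A(\varphi_R\tau\rho)=\sum_{|\beta|\leq k}\partial^\beta g_{R,\beta}$. Here $g_{R,\beta}=\varphi_Rg_\beta$ for $|\beta|=k$, while for $|\beta|<k$
\[
r_R^{k-|\beta|}|g_{R,\beta}|\leq C\,\one_{\supp\varphi_R}\Big(\rho+\sum_{|\alpha|\leq k}r_R^{k-|\alpha|}|g_\alpha|\Big).
\]
Rescaling and division by $p_R$ multiply the $L^1$ norm of $g_{R,\beta}$ by $r_R^{k-|\beta|}/p_R$. By the bounded overlap, we may therefore choose $L_R$ with
\[
\sum_Rp_RL_R\leq C\big(1+\delta+L\sup_Rr_R\big)\leq3C .
\]
By \eqref{content} we may define $\delta_R$ by
\[
p_R\delta_R=\sum_{|\alpha|=k}\int\varphi_R|g_\alpha|+\int_{\R^n\setminus E}\varphi_R\rho+CM\delta\,p_R .
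\]
These quantities sum to at most $\delta+CM\delta$, which proves (2).
\end{proof}

\section{Proofs}

We first recall how balanced measures are recognized by convex functions. For measures on the sphere this is done in Section 2 of \cite{GR}, and we include the short argument in the form that we need. Given a compact convex set $K$ and a closed set $\Gamma$, let $\mathcal F(K,\Gamma)$ be the countable family of those maxima of finitely many affine functions with rational coefficients which are positive on $K\cap\Gamma$.

\begin{lem}\label{dual}
A probability measure $\nu$ on $K$ is $\Gamma$-balanced if and only if $\int f\,d\nu\geq0$ for all $f\in\mathcal F(K,\Gamma)$.
\end{lem}

\begin{proof}
The condition is necessary by Jensen's inequality. Suppose that it holds. Then $K\cap\Gamma\neq\emptyset$, since otherwise $f=-1$ would be allowed. The probability measures $\sigma$ on $K$ with $[\sigma]\in\Gamma$ form a weakly compact set $W$, and their mixtures form a compact convex set. If $\nu$ is not such a mixture, the Hahn--Banach theorem gives $h\in C(K)$ with $\int h\,d\nu<0<\min_{\sigma\in W}\int h\,d\sigma$. The function
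\[
v\mapsto\min\Big\{\int h\,d\sigma\colon\sigma\text{ is a probability measure on }K,\ [\sigma]=v\Big\}
\]
is convex and lower semicontinuous on $K$. It does not exceed $h$ and is positive on $K\cap\Gamma$. Hence each point of $K\cap\Gamma$ admits an affine minorant of $h$ on $K$, with rational coefficients, which is positive at that point. By compactness, the maximum $f$ of finitely many of them lies in $\mathcal F(K,\Gamma)$. But $\int f\,d\nu\leq\int h\,d\nu<0$, a contradiction.
\end{proof}

The following statement is the core of the paper. It is formulated in the setting of Section 2.

\begin{thm}\label{core}
Let $f\colon\R^m\to\R$ be convex and non-negative on $K\cap\Lambda^\ell$. If $(\rho_j,\tau_j)$ are $(L,\delta_j)$-pairs and $\delta_j\to0$, then $\liminf_j\int f(\tau_j)\rho_j\geq0$.
\end{thm}

\begin{proof}
Suppose not. After passing to a subsequence and multiplying $f$ by a positive constant, we have $\int f(\tau_j)\rho_j\leq-3$ for all $j$. For a pair with barycenter $b$ put
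\[
\Phi(\rho,\tau)=\int f(\tau)\rho-|b|^2 .
\]
Then $|\Phi|\leq H:=1+\max_K|f|$. Let $\Psi(L',\delta')$ be the infimum of $\Phi$ over all $(L',\delta')$-pairs, with $\inf\emptyset=+\infty$, and let
\[
\Psi_*=\inf_{L'\geq0}\ \sup_{\delta'>0}\ \Psi(L',\delta').
\]
Our assumption gives $-H\leq\Psi_*\leq-3$. When a pair with barycenter $b$ is split by Lemma~\ref{split}, we write $\Phi$ for the value of the functional on it, and $\Phi_R$, $b_R$ for the values and barycenters of the pieces. Pieces with $p_R=0$ are omitted.

\smallskip
\emph{Step 1. The pieces cannot go much below $\Psi_*$.} We claim that for each $\eta>0$ there is $\gamma(\eta)\in(0,2^{-\ell}]$ such that every splitting with $M\delta\leq\gamma(\eta)$ satisfies
\begin{equation}\label{below}
\sum_Rp_R(\Psi_*-\Phi_R)_+\leq\eta .
\end{equation}
Put $L'=8HC_0/\eta$, and choose $\delta'$ with $\Psi(L',\delta')\geq\Psi_*-\eta/2$. The pieces which are $(L',\delta')$-pairs contribute at most $\eta/2$. By Lemma~\ref{split}(2) and Chebyshev's inequality, the remaining ones have total weight at most $C_0/L'+C_0M\delta/\delta'$. Thus they contribute at most $\eta/4+2HC_0M\delta/\delta'$, and the claim follows.

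\smallskip
\emph{Step 2. Splitting lowers $\Phi$ by the variance of the barycenters.} The part of $\rho$ which is not covered by the pieces has mass at most $\delta$. Hence $|\sum p_Rb_R-b|\leq\delta$, and
\begin{align*}
\sum_Rp_R|b_R-b|^2&\leq\sum_Rp_R|b_R|^2-|b|^2+2\delta,\\
\sum_Rp_R\Phi_R&\leq\int f(\tau)\rho+H\delta-\sum_Rp_R|b_R|^2 .
\end{align*}
Add these inequalities and subtract $\Psi_*\sum p_R$, which is at least $\Psi_*$ because $\Psi_*<0$. Together with \eqref{below} this gives, whenever $M\delta\leq\gamma(\eta)$,
\begin{equation}\label{variance}
\sum_Rp_R(\Phi_R-\Psi_*)_++\sum_Rp_R|b_R-b|^2\leq\Phi-\Psi_*+(H+2)\delta+\eta .
\end{equation}

\smallskip
\emph{Step 3. Almost minimizers exist with a fixed bound on the lower order terms.} Let $L_0=4C_0$. We claim that for all $\eta,\delta_0>0$ there is an $(L_0,\delta_0)$-pair with $\Phi\leq\Psi_*+\eta$.

Choose $L'$ with $\sup_\delta\Psi(L',\delta)<\Psi_*+\eta/8$, and put $M=C_0(1+L')^\ell$. For a small $\delta$ take an $(L',\delta)$-pair with $\Phi<\Psi_*+\eta/8$, and split it along an arbitrary subspace $P$. If $\delta$ is small enough, then \eqref{variance}, used with $\eta/8$, gives
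\[
\sum_Rp_R(\Phi_R-\Psi_*)_+\leq\eta/2 .
\]
Also, the pieces which are $(L_0,\delta_0)$-pairs have total weight at least
\[
1-\delta-\frac14-\frac{C_0M\delta}{\delta_0}\geq\frac12 .
\]
One of them therefore has $\Phi_R\leq\Psi_*+\eta$.

\smallskip
\emph{Step 4. Projection onto the gap.} The set $Z=\{v\in K\colon f(v)\leq-1\}$ is compact and disjoint from $\Lambda^\ell$. A gap of a vector is also a gap of all nearby vectors. Hence there is $c_0>0$ such that every $v\in Z$ admits an $\ell$-dimensional subspace on which $|A(\xi)v|\geq c_0|\xi|^k$. Let $\kappa$ be the number given by Lemma~\ref{gap} for $c_0$ and $L_0$. Put
\[
M=C_0\max\{(1+L_0)^\ell,1/\kappa\},\qquad\eta=\kappa^2/4,
\]
and fix $\delta\in(0,\kappa]$ with $M\delta\leq\gamma(\eta)$ and $(H+2)\delta\leq\eta$.

By Step 3 there is an $(L_0,\delta)$-pair $(\rho,\tau)$ with $\Phi\leq\Psi_*+\eta\leq-2$. Its barycenter satisfies
\[
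f(b)\leq\int f(\tau)\rho=\Phi+|b|^2\leq-1,
\]
so $b\in Z$. Split the pair along a subspace $P$ on which $|A(\xi)b|\geq c_0|\xi|^k$. By Lemma~\ref{split}(1), the cubes $Q$ and the functions $\varphi_Q$ satisfy the assumptions of Lemma~\ref{gap}. On the other hand, \eqref{variance} gives $\sum p_R|b_R-b|^2\leq3\eta<\kappa^2$. By the Cauchy--Schwarz inequality,
\[
\sum_Q\Big|\int\varphi_Q(\Pi x)(\tau-b)\rho\,dx\Big|\leq\sum_Rp_R|b_R-b|<\kappa .
\]
This contradicts \eqref{deviation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume first that the coefficients are constant. Multiplying $\tau_j$ by a constant, we may suppose that $K$ lies in the unit ball. Fix $f\in\mathcal F(K,\Lambda^\ell)$ and $0\leq\phi\in C_c^\infty(\Omega)$ with $\int\phi\,d\mu>0$. For large $j$ consider the probability measures $\mu_j'=\phi\mu_j/\int\phi\,d\mu_j$. They form an $\ell$-thin sequence. By \eqref{leibniz}, the measures $\tau_j\mu_j'$ satisfy \eqref{pde} on $\R^n$, with new right-hand sides supported in $\supp\phi$. After a fixed rescaling all the supports lie in $B(0,1/2)$.

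We may take the sets $E_j$ to be open, by replacing them with unions of covering balls. Let $\theta_j\geq0$ be a smooth mollifier, and define
\[
\rho_j=\theta_j*\mu_j',\qquad\tau_j'\rho_j=\theta_j*(\tau_j\mu_j').
\]
Since $K$ is convex, we can take $\tau_j'$ with values in $K$. If the support of $\theta_j$ is small enough, then $\int_{E_j}\rho_j\geq\mu_j'(E_j)-1/j$. Thus $(\rho_j,\tau_j')$ are $(L,\delta_j)$-pairs with a fixed $L$ and $\delta_j\to0$. Jensen's inequality gives $\int f(\tau_j')\rho_j\leq\int f(\tau_j)\,d\mu_j'$. By Theorem~\ref{core} and \eqref{young},
\[
\int\phi(x)\int f\,d\nu_x\,d\mu(x)\geq0 .
\]
As $\phi$ is arbitrary and $\mathcal F(K,\Lambda^\ell)$ is countable, for $\mu$-almost every $x$ we have $\int f\,d\nu_x\geq0$ for all $f$ in this family. Lemma~\ref{dual} completes the proof in this case.

In general the statement is local, so we may assume that the coefficients are bounded. Define
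\[
J_xv=\big(v,(A_\alpha(x)v)_{|\alpha|=k}\big),\qquad
\widetilde\A\big(v,(w_\alpha)_{|\alpha|=k}\big)=\sum_{|\alpha|=k}\partial^\alpha w_\alpha .
\]
The maps $x\mapsto J_x\tau_j(x)$ satisfy the assumptions of the theorem for the constant coefficient operator $\widetilde\A$. Their limit measures are $(J_x)_*\nu_x$. Hence, for $\mu$-almost every $x$, the measure $(J_x)_*\nu_x$ is a mixture of measures $\tilde\sigma$ whose barycenters have no $\ell$-dimensional gap for $\widetilde\A$. Almost every $\tilde\sigma$ is carried by $J_x(K)$. Since $J_x$ is linear and injective, $\tilde\sigma=(J_x)_*\sigma$ and $[\tilde\sigma]=J_x[\sigma]$. The symbol of $\widetilde\A$ applied to $J_xv$ equals $A(x,\xi)v$, so $[\sigma]\in\Lambda^\ell_x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{L1}]
Let $K$ be the closed unit ball, $\mu_j=|u_j|\,dx$ and $\tau_j=u_j/|u_j|$. Choose $\epsilon_j\to0$ such that the measure of $E_j=\{|u_j|>\epsilon_j\}$ tends to $0$. These sets show that $(\mu_j)$ is $n$-thin. Let $\nu$ be a limit point of the distributions of directions. Along a subsequence the images of $\mu_j$ under $x\mapsto(x,\tau_j(x))$ converge on $\overline\Omega\times K$ to a measure with second marginal $\nu$. Hence
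\[
\nu=\int_\Omega\nu_x\,d\mu(x)+\nu^\partial,
\]
where $\nu^\partial$ comes from $\partial\Omega\times K$. Its first moment is $u(\partial\Omega)=0\in\Lambda^n$. Every $f\in\mathcal F(K,\Lambda^n)$ has non-negative integral against the first term by Theorem~\ref{main}, and against the second by Jensen's inequality. It remains to apply Lemma~\ref{dual}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{L2}]
Let $D(v)=v/(1+|v|)$, and apply Theorem~\ref{main} to $(1+|\tau_j|)\mu_j$ and $D(\tau_j)$. Their product is still $u_j$. The $L^2$ bound allows test functions of linear growth in \eqref{young}, so the new limit measures are
\[
\tilde\nu_x=c_x^{-1}D_*\big((1+|v|)\nu_x\big),\qquad c_x=\int(1+|v|)\,d\nu_x .
\]
Thus $\tilde\nu_x=\int\tilde\sigma\,d\pi(\tilde\sigma)$ with $[\tilde\sigma]\in\Lambda^n_x$, for $\mu$-almost every $x$. The measure $\tilde\nu_x$ is carried by the open unit ball, and so is almost every $\tilde\sigma$. Put
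\[
c(\tilde\sigma)=\int(1-|w|)\,d\tilde\sigma(w)>0,\qquad
\sigma=c(\tilde\sigma)^{-1}(D^{-1})_*\big((1-|w|)\tilde\sigma\big).
\]
Then $\sigma$ is a probability measure and $[\sigma]=[\tilde\sigma]/c(\tilde\sigma)\in\Lambda^n_x$. Since $(1-|D(v)|)(1+|v|)=1$, we have $\nu_x=\int\sigma\,c_xc(\tilde\sigma)\,d\pi(\tilde\sigma)$. So $\nu_x$ is balanced.

Write this decomposition as $\nu_x=\int\sigma\,d\pi_x(\sigma)$. Two applications of Jensen's inequality give
\[
\int F\,d\nu_x\geq\int F([\sigma])\,d\pi_x\geq\int G([\sigma])\,d\pi_x\geq G([\nu_x]).
\]
Finally, $\liminf\int F(\tau_j)\,d\mu_j\geq\int\!\int F\,d\nu_x\,d\mu$ by \eqref{young}, because $F\geq0$.
\end{proof}

For the converse we use lamination and duality, as is customary for Young measures, and the following theorem of Kirchheim and Kristensen (\cite{KK}, Theorem 1.1). Let $\Lambda=-\Lambda$ be a cone which spans $\R^m$. If $q\colon\R^m\to\R$ is positively $1$-homogeneous and convex on all lines with direction in $\Lambda$, then for each $b\in\Lambda$ there is a linear function $l\leq q$ with $l(b)=q(b)$.

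\begin{proof}[Proof of Theorem~\ref{converse}]
Write $\Lambda=\Lambda^n$. Let $\|w\|_\A$ be the infimum of $\sum_{|\alpha|\leq k}\|g_\alpha\|_1$ over all representations $\A w=\sum\partial^\alpha g_\alpha$ in $\Omega$. Clearly $\|w\|_\A\leq C\|w\|_1$. Let $Y$ be the set of limits of distributions of directions of sequences of bounded functions satisfying \eqref{gen} and $\|u_j\|_\A\to0$. It is closed by a diagonal argument.

The set $Y$ is also convex, by the argument of \cite{GR}. Indeed, given two such sequences, choose $i(j)\geq j$ so that the integral of $|u_j|$ over $\{u'_{i(j)}\neq0\}$ is at most $1/j$. Up to an $L^1$ error of $1/j$, the two terms of $tu_j+(1-t)u'_{i(j)}$ then have disjoint supports. After normalization this sequence generates the corresponding convex combination.

Define \emph{laminates} recursively. Dirac masses are laminates. If $\sigma_1,\sigma_2$ are laminates with $[\sigma_1]-[\sigma_2]\in\Lambda$ and $0<t<1$, then $t\sigma_1+(1-t)\sigma_2$ is a laminate. We claim that for a laminate $\sigma$ and a Borel set $V\subset\Omega$ there are functions $z_N$, vanishing outside $V$, such that $\|z_N\|_\A\to0$, the values of $[\sigma]+z_N$ on $V$ lie in $\supp\sigma$, and
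\begin{equation}\label{laminate}
h([\sigma]+z_N)\one_V\overset{*}{\rightharpoonup}\Big(\int h\,d\sigma\Big)\one_V\quad\text{in }L^\infty\text{ for all }h\in C(\R^m).
\end{equation}

For a Dirac mass take $z_N=0$. For $\sigma=t\sigma_1+(1-t)\sigma_2$ put $v=[\sigma_1]-[\sigma_2]$, and choose a unit vector $\xi$ with $A(\xi)v=0$. Let $\chi$ be the $1$-periodic function equal to $1-t$ on $[0,t)$ and to $-t$ on $[t,1)$, and let $\chi_N(x)=\chi(N\xi\cdot x)$. Then $\A(\chi_Nv)=0$. For $\varphi\in C_c^\infty(\Omega)$, formula \eqref{leibniz} gives
\[
\A(\varphi\chi_Nv)=\sum_{|\beta|<k}\partial^\beta(c_\beta\chi_N)
\]
with smooth $c_\beta$ independent of $N$. As $\chi_N$ is the derivative in the direction $\xi$ of a function of size $O(1/N)$, we get $\|\varphi\chi_Nv\|_\A\to0$. Approximating $\one_V$ in $L^1$ by such $\varphi$, we obtain $\|\one_V\chi_Nv\|_\A\to0$. On $V$ the function $[\sigma]+\chi_Nv$ takes the values $[\sigma_1]$ and $[\sigma_2]$, on sets whose indicators converge weakly$^*$ to $t\one_V$ and $(1-t)\one_V$. The claim follows by applying the induction hypothesis on these two sets and passing to a diagonal sequence.

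Now let $\nu$ be a $\Lambda$-balanced measure on the sphere, and suppose that $\nu\notin Y$. Then there is a continuous function $h$ on the sphere with $\int h\,d\nu<0$ and $\int h\,d\nu'\geq0$ for all $\nu'\in Y$. Extend $h$ to be positively $1$-homogeneous, and put
\[
q(v)=\inf\Big\{\int h\,d\sigma\colon\sigma\text{ is a laminate},\ [\sigma]=v\Big\}.
\]
This function is positively $1$-homogeneous, convex along $\Lambda$, and at most $h$.

Let us show that $q\geq0$ on $\Lambda$. Take a laminate $\sigma\neq\delta_0$ with $[\sigma]\in\Lambda$, and let $\sigma^{(j)}$ be its image under $v\mapsto jv$. Then $(1-1/j)\delta_0+\sigma^{(j)}/j$ is a laminate, and it has the same integrals as $\sigma$ against $1$-homogeneous functions. Apply \eqref{laminate} to it with $V=\Omega$ and $N=N(j)$ large. After normalization we obtain a sequence which shows that $Y$ contains a positive multiple of the image of $|v|\sigma$ under $v\mapsto v/|v|$. Hence $\int h\,d\sigma\geq0$.

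The function $q$ is finite. Indeed, if $q(v)=-\infty$, then $q(v+w)\leq\frac12q(v)+\frac12h(v+2w)=-\infty$ for all $w\in\Lambda$. Since $\Lambda$ spans, this would give $q(0)=-\infty$. By the theorem of Kirchheim and Kristensen, every probability measure $\sigma$ on the sphere with $[\sigma]\in\Lambda$ satisfies $\int h\,d\sigma\geq q([\sigma])\geq0$. As $\nu$ is a mixture of such measures, $\int h\,d\nu\geq0$, a contradiction.
\end{proof}

\section{Examples}

\begin{example}\label{flat}
Let $\Omega$ be bounded, let $W$ be a subspace of dimension $\ell-1$, and let $A(\xi)b=0$ for all $\xi\in W^\perp$. The measure $b\,\HH^{\ell-1}|_W$ is $\A$-free, and the constant sequence $\HH^{\ell-1}|_W$ is $\ell$-thin. If $k=1$, then $\{\xi\colon A(\xi)b=0\}$ is a subspace, so every $b\in\Lambda^\ell$ arises in this way. For such operators $\Lambda^\ell$ cannot be replaced in Theorem~\ref{main} by a smaller set.
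\end{example}

\begin{example}\label{BD}
Let $n\geq2$ and let $\Omega$ be bounded. Suppose that the symmetric gradients $e(w_j)=\frac12(\nabla w_j+\nabla w_j^t)$ are bounded in $L^1$ and tend to $0$ in measure. The full gradients need not be bounded in $L^1$ \cite{Orn}, so the first order theory does not apply to them. The fields $e(w_j)$ satisfy the second order Saint-Venant equations, whose wave cone consists of the matrices $e=\frac12(a\otimes\xi+\xi\otimes a)$; see \cite{DR}. By Theorem~\ref{main}, the limiting distributions of directions are balanced with respect to this cone. For instance, $|\tr e|\leq|e|$ on the cone. With $\dev e=e-\frac1n(\tr e)I$, inequality \eqref{ineq} therefore gives
\[
\liminf_{j\to\infty}\int\phi\,\Big(|\dev e(w_j)|-\sqrt{1-1/n}\,\Div w_j\Big)\,dx\geq0 .
\]
The displacements $(s_j(x_1),0,\dots,0)$ with $s_j'\geq0$ show that the constant is sharp.
\end{example}

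\begin{example}\label{plate}
Let $\A M=\Div\Div M$ on symmetric matrices. Here $A(\xi)M=M\xi\cdot\xi$, so $\Lambda^\ell$ consists of the matrices with fewer than $\ell$ positive and fewer than $\ell$ negative eigenvalues. Each of them has an isotropic subspace of dimension $n-\ell+1$, and so arises as in Example~\ref{flat}. Let $\lambda_1\leq\dots\leq\lambda_n$ denote the eigenvalues. The sum of the smallest $n-\ell+1$ of them is a concave function, non-positive on $\Lambda^\ell$. Under the assumptions of Theorem~\ref{main} we get
\[
\limsup_{j\to\infty}\int\phi\,(\lambda_1+\dots+\lambda_{n-\ell+1})(\tau_j)\,d\mu_j\leq0 .
\]
For $n=2$ this operator expresses the equilibrium of bending moments in a plate. Corollary~\ref{L2} then bounds from below the compliance of plates of vanishing area, for an arbitrary convex, possibly anisotropic, energy density $F\geq0$. For $F(M)=|M|^2$ one can take $G(M)=\max\{|M|^2,(\tr M)^2\}$.
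\end{example}

Lemma~\ref{split} uses the locality of $\A$, whereas the gap principle of \cite{AW} is purely Fourier-analytic. This suggests the following problem.

\begin{qu}
Does Theorem~\ref{main} hold when $\A$ is replaced by a matrix of classical pseudodifferential operators of order zero?
\end{qu}

\end{document}
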